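\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\code}{code}

\title{Universal Diophantine Equations in\\ Four Natural or Five Integer Unknowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We represent every recursively enumerable set by a Diophantine equation in four natural number unknowns, and by one in five integer unknowns, with explicit bounds on the degree.

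A pair $(\nu,\delta)$ is universal if $\nu$ unknowns and degree $\delta$ suffice for all such sets. Bayer and David formally verified the pair $(11,\,1.69\cdot10^{63})$ over $\Z$. Sun has since obtained eight unknowns over $\N$ and nine over $\Z$, in degrees above $10^{37}$, and Sun and Xie are reported to have reached five integer unknowns.

We prove that $(4,\,2\,292\,556)$ is universal over $\N$ and that $(5,\,8\,023\,964)$ is universal over $\Z$. The construction uses neither binomial coefficients nor a Diophantine definition of exponentiation. It stores the unknowns of a given equation as residues of the index of one Pell solution, and it checks the equation modulo a Lucas number that is not itself an unknown.
\end{abstract}

\section{Introduction}

\subsection{Hilbert's Tenth Problem}
Hilbert asked for an algorithm that decides whether a polynomial with integer coefficients has an integer zero. Write $\N=\{0,1,2,\dots\}$. A polynomial $P\in\Z[a,z_1,\dots,z_\nu]$ \emph{represents} a set $\A\subseteq\N$ over $\N$ if
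\[
a\in\A\iff\exists z_1,\dots,z_\nu\in\N\colon P(a,z_1,\dots,z_\nu)=0
\]
for all $a\in\N$. Representations over $\Z$ are defined in the same way, with the unknowns $z_i$ ranging over $\Z$. By the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{DPR,M70}, the representable sets are exactly the recursively enumerable ones. Some of these are undecidable, so Hilbert's algorithm does not exist.

\subsection{Universal Pairs}
We say that $(\nu,\delta)_\N$ is \emph{universal} if every recursively enumerable set has a representation over $\N$ with at most $\nu$ unknowns and total degree at most $\delta$. The parameter $a$ counts towards the degree. Universal pairs $(\nu,\delta)_\Z$ are defined likewise.

Jones~\cite{Jones} proved that $(58,4)_\N$ is universal, and Sun~\cite[Theorem~1.2]{Sun26} improved this to $(47,4)_\N$. At the other extreme one asks for as few unknowns as possible. The main theorem of Bayer and David~\cite{BD}, which formalizes their joint work with Ha{\ss}ler, Matiyasevich and Schleicher~\cite{BDHMS}, turns any universal pair $(\nu,\delta)_\N$ into a universal pair over $\Z$ with eleven unknowns. Its degree has order $\delta^2(2\delta+1)^{\nu+1}$.

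\subsection{New Bounds over $\N$ and $\Z$}
We lower the number of unknowns, and at the same time replace the exponential dependence on $\nu$ by a polynomial one.

\begin{theorem}\label{thm:pairs}
Let $(\nu,\delta)_\N$ be universal, with $\nu\ge2$ and $\delta\ge3$, and put $\omega=\binom{\nu+1+\lceil\delta/2\rceil}{\nu+1}$. Then
\[
\big(4,\eta_\N(\nu,\delta)\big)_\N\qquad\text{and}\qquad\big(5,\eta_\Z(\nu,\delta)\big)_\Z
\]
are universal, where
\[
\eta_\N(\nu,\delta)=1824\,\omega+1216\,\nu+1004,\qquad
\eta_\Z(\nu,\delta)=6384\,\omega+4256\,\nu+3532 .
\]
\end{theorem}

Jones' published pair $(58,4)_\N$ gives $(4,\,3\,409\,452)_\N$ and $(5,\,11\,933\,100)_\Z$. Sun's pair $(47,4)_\N$, which comes from a preprint, gives
\[
(4,\ 2\,292\,556)_\N\qquad\text{and}\qquad(5,\ 8\,023\,964)_\Z .
\]

\begin{corollary}\label{cor:htp}
No algorithm decides whether a polynomial equation in four unknowns of degree at most $2\,292\,556$ has a solution in $\N$. No algorithm decides whether one in five unknowns of degree at most $8\,023\,964$ has a solution in $\Z$.
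\end{corollary}

Both statements come from the following reduction, which applies to an arbitrary polynomial.

\begin{theorem}\label{thm:unknowns}
Let $\nu\ge2$ and $\delta\ge3$, and let $P\in\Z[a,z_1,\dots,z_\nu]$ have degree at most $\delta$. There are integer polynomials $Q$ and $\tilde Q$, of degrees at most $\eta_\N(\nu,\delta)$ and $\eta_\Z(\nu,\delta)$ respectively, such that the following are equivalent for every $a\in\N$:
\begin{enumerate}
\item $P(a,z_1,\dots,z_\nu)=0$ for some $z_1,\dots,z_\nu\in\N$;
\item $Q(a,v,g,h,z)=0$ for some $v,g,h,z\in\N$;
\item $Q(a,v,g,h,z)=0$ for some $v,g,h\in\Z$ and $z\in\N$;
\item $\tilde Q(a,v,g,h,x,z)=0$ for some $v,g,h,x,z\in\Z$.
\end{enumerate}
\end{theorem}

By Putnam's device~\cite{Putnam}, the set represented by $P$ is the set of nonnegative values of $(a+1)(1-Q^2)-1$ on $\N^5$. In particular, the primes are the nonnegative values of a polynomial in five variables.

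\section{Related Work}
Matiyasevich and Robinson~\cite{MR} reduced every Diophantine equation over $\N$ to thirteen unknowns. Matiyasevich then reached nine; a proof is in~\cite{Jones}. Over $\Z$, Sun~\cite{Sun21} reached eleven, and this is the construction whose degree is computed in~\cite{BD,BDHMS}. In 2026 Sun~\cite{Sun26} saved one further unknown over $\N$ and two over $\Z$. All these reductions from nine or eleven unknowns downwards express a condition on binary digits through a central binomial coefficient.

\begin{center}
\begin{tabular}{lll}
\toprule
 & over $\N$ & over $\Z$\\
\midrule
Matiyasevich, Jones~\cite{Jones} & $(9,\ 1.64\cdot10^{45})$ & \\
Bayer et al.~\cite{BD,BDHMS} & & $(11,\ 1.69\cdot10^{63})$\\
Sun~\cite{Sun26} & $(8,\ 3.56\cdot10^{37})$ & $(9,\ 1.43\cdot10^{38})$\\
Sun and Xie, as reported in~\cite{SunQ} & $5$ unknowns (a consequence) & $5$ unknowns\\
Theorem~\ref{thm:pairs} & $(4,\ 2\,292\,556)$ & $(5,\ 8\,023\,964)$\\
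\bottomrule
\end{tabular}
\end{center}

The closest result is that of Sun and Xie. According to the introduction of~\cite{SunQ}, they represent all recursively enumerable sets uniformly with five integer unknowns. We know their work only through this report, which states neither a degree nor a smaller count over $\N$, so we cannot compare methods. We make no claim to the number five over $\Z$ by itself. What goes beyond the results known to us is the count of four over $\N$ (and over $\Z^3\times\N$), together with both degree bounds.

Several of our tools are borrowed. The idea of making the parameter of a Pell equation congruent to different values modulo different numbers is Matiyasevich's~\cite{M70}, as is the recovery of indices from congruences between Lucas numbers. Coding by the Chinese remainder theorem goes back to G\"odel. Lemma~\ref{lem:combine} adapts the relation combining of~\cite{MR} to nested square roots. Sun~\cite{Sun26} uses a free residue of the last Pell index as an additional witness, and we do the same. Quadratic reciprocity is combined with Dirichlet's theorem for purposes of definability by J.~Robinson~\cite{JR}, and reciprocity is used to enforce a sign over $\Q$ in~\cite{SunQ}.

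\section{Preliminaries}
We fix $P$ as in Theorem~\ref{thm:unknowns} and let $\A$ be the set it represents over $\N$. Put
\[
k=6\omega+4\nu,\qquad D=19(k+2),
\]
and choose $K\in\{k+1,k+3\}$ coprime to $6$. Then $k$ and $D$ are even, $K>k\ge68$, and $8K\le D$. We write $\square$ for the set of perfect squares.

\subsection{Lucas Sequences}
For $n\in\Z$, the polynomials $\psi_n(B)$ and $\chi_n(B)$ satisfy the recurrence $x_{n+1}=Bx_n-x_{n-1}$, with $\psi_0=0$, $\psi_1=1$, $\chi_0=2$ and $\chi_1=B$. We use the standard identities $\chi_{-n}=\chi_n$, $\psi_{-n}=-\psi_n$ and
\begin{gather}
\chi_{mn}(B)=\chi_m(\chi_n(B)),\qquad \chi_{2m}(B)=(B^2-4)\psi_m(B)^2+2,\qquad\psi_m(2)=m,\label{eq:ident}\\
\chi_w(B)\equiv wB\pmod{B^3}\quad\text{for } w\equiv1\pmod4 .\label{eq:linear}
\end{gather}

\begin{lemma}[Pell's equation, {\cite[Lemma~2.1]{Sun26}}, formalized in~\cite{BD}]\label{lem:pell}
For $B,h\in\Z$, we have $(B^2-4)h^2+4\in\square$ if and only if $h=\psi_m(B)$ for some $m\in\Z$.
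\end{lemma}

Fix an odd $A_0>0$ such that $A=A_0^2-2>4k$. When no argument is shown, $\psi_n$ and $\chi_n$ are evaluated at $A$. Put $\Delta=A^2-4$, $\alpha=(A+\sqrt\Delta)/2$ and $\OO=\Z[\alpha]$. A bar denotes conjugation in $\Q(\alpha)$, and $\Tr\kappa=\kappa+\bar\kappa$. We call $\kappa$ \emph{totally positive} if $\kappa>0$ and $\bar\kappa>0$. We have
\[
\chi_n=\alpha^n+\alpha^{-n},\qquad \psi_n=(\alpha^n-\alpha^{-n})/\sqrt\Delta,\qquad \chi_{r+1}>2k\chi_r\quad(r\ge0).
\]
Since $A$ is odd, $\chi_n$ is odd whenever $3\nmid n$.

\begin{lemma}[Periods]\label{lem:period}
Let $q\ne0$.
\begin{enumerate}
\item $\alpha^{2q}\equiv1\pmod{\psi_q\OO}$.
\item Modulo $\chi_q$ we have $\chi_{x+2q}\equiv-\chi_x$, and every $\chi_x$ is congruent to exactly one of the numbers $0$ and $\pm\chi_r$ with $0\le r<|q|$. Moreover, $\chi_x\equiv\chi_{x'}$ if and only if $x\equiv\pm x'\pmod{4q}$.
\item Let $\pi$ be an odd prime dividing $\chi_q$. Modulo a prime of $\OO$ above $\pi$, the order of $\alpha$ divides $4q$, does not divide $2q$, and divides $\pi-1$ or $\pi+1$.
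\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from $\alpha^{2q}-1=\alpha^q\sqrt\Delta\,\psi_q$. For part 2 we may assume $q>0$. Since $\chi_{x+2q}+\chi_x=\chi_q\chi_{x+q}$, the residues of $\chi_0,\dots,\chi_{2q}$ are $\chi_0,\dots,\chi_{q-1},0,-\chi_{q-1},\dots,-\chi_0$. They are distinct because $2\chi_{q-1}<\chi_q$. In part 3 we have $\alpha^{2q}\equiv-1$, and $\alpha^\pi\equiv\alpha^{\pm1}$ because $\alpha^\pi$ is again a root of $t^2-At+1$.
\end{proof}

\subsection{Lucas Polynomials}\label{sec:lucaspoly}
A \emph{Lucas polynomial} of degree at most $d$ is a Laurent polynomial
\[
f=\sum_{|i|\le d}\kappa_iu^i,\qquad\kappa_i\in\Q(\alpha),\quad\kappa_{-i}=\bar\kappa_i .
\]
Equivalently, it is a rational polynomial of degree at most $d$ in $X=u+u^{-1}$ and $Y=(u-u^{-1})/\sqrt\Delta$. We write $f(n)$ for its value at $u=\alpha^n$, that is, at $(X,Y)=(\chi_n,\psi_n)$. For example, $\chi_{dn+c}$ and $\psi_{dn+c}$ are Lucas polynomials of degree $d$. Let $\LL$ be the ring of Lucas polynomials $f$ with $f(0)\in\Z$.

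\begin{lemma}[Chinese remainders]\label{lem:crt}
Let $f,f'\in\LL$ be nonzero.
\begin{enumerate}
\item If $f$ and $f'$ have no common zero $u\in\mathbb C^\times$ and $\gcd(f(0),f'(0))=1$, then they generate the unit ideal of $\LL$.
\item Every element of $\LL$ is congruent modulo $f\LL$ to one of degree at most $\deg f$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $E,E'\in\Q(\alpha)[u^{\pm1}]$ with $Ef+E'f'=1$. Averaging under the involution $(\alpha,u)\mapsto(\bar\alpha,u^{-1})$ makes them Lucas polynomials. Replacing them by $E+cf'$ and $E'-cf$ with $c\in\Q$, we can make $(E(0),E'(0))$ any prescribed rational solution of $sf(0)+s'f'(0)=1$. We choose an integral one.

For part 2, subtract multiples $(\kappa u^i+\bar\kappa u^{-i})f$ with $i\ge1$ until the degree is at most $\deg f$. Then change the quotient by a rational constant so that it vanishes at $n=0$.
\end{proof}

Only finitely many elements of $\LL$ occur in this paper, even counting the cofactors in congruences and in B\'ezout identities. Once they are fixed, we choose a large positive multiple $L$ of $2A$ that clears their denominators as polynomials in $X,Y$. We then substitute
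\begin{equation}\label{eq:param}
X=2+4\Delta L^2v,\qquad Y=4L\rho,\qquad\text{where}\quad\rho^2=v(1+\Delta L^2v).
\end{equation}
The last equation is equivalent to $X^2-\Delta Y^2=4$. Since $(X,Y)\equiv(2,0)\pmod L$, each of our Lucas polynomials becomes an element of $\Z[v,\rho]$ of no greater degree. We call $n$ \emph{admissible} if $(\chi_n,\psi_n)$ has the form~\eqref{eq:param} with $v,\rho\in\Z$. At admissible $n$, our congruences and coprimality relations in $\LL$ become the same relations between integers.

\begin{lemma}\label{lem:admissible}
Every integer solution $(v,\rho)$ of $\rho^2=v(1+\Delta L^2v)$ comes from an admissible $n$, and this $n$ is even. All multiples of some positive integer are admissible.
\end{lemma}
\begin{proof}
If $v<0$, then $|v|$ and $\Delta L^2|v|-1$ are coprime and their product is a square. So the second number is a square, which is impossible modulo $4$. Hence $X>0$, and Lemma~\ref{lem:pell} gives $(X,Y)=(\chi_n,\psi_n)$. Since $A\mid\psi_n$, the index $n$ is even.

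Conversely, let $n'$ be any multiple of the order of $\alpha$ modulo $4L\OO$. Then $4L\mid\psi_{n'}$, and $2n'$ is admissible because $\chi_{2n'}=2+\Delta\psi_{n'}^2$ and $\psi_{2n'}=\psi_{n'}\chi_{n'}$.
\end{proof}

Constants implied by $O$, $\ll$ and $\asymp$ may depend on $P$ and on all choices up to and including $L$. They never depend on $a$, on the unknowns, or on the constant $C$ introduced in Section~\ref{sec:coding}.

\subsection{A Gap Lemma}
The next lemma bounds how well a short sum in $\OO$ can approximate an integer. It involves only the norms of the summands, so it is insensitive to multiplying them by powers of $\alpha$.

\begin{lemma}\label{lem:gap}
Let $t$ be a nonzero integer and let $\beta_1,\dots,\beta_s\in\OO$ be nonzero. If no subsum of the $\beta_i$ equals $t$, then
\[
\Big|t-\sum_{i=1}^s\beta_i\Big|\ \ge\ \frac1{2|t|}\prod_{i=1}^s\big(1+2s|\beta_i\bar\beta_i|\big)^{-1}.
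\]
\end{lemma}
\begin{proof}
Order the terms so that $|\beta_1|\ge\dots\ge|\beta_s|$, and put $t_j=t-\beta_1-\dots-\beta_j$. Each $t_j$ is a nonzero algebraic integer, so $|t_j|\ge1/|\bar t_j|$. Let $j\ge0$ be least such that $j=s$ or $|\beta_{j+1}|\le|t_j|/(2s)$. Then $|t_s|\ge|t_j|/2\ge1/(2|\bar t_j|)$.

For $i<j$ we have $|\beta_{i+1}|>1/(2s|\bar t_i|)$, and hence $|\bar\beta_{i+1}|<2s|\beta_{i+1}\bar\beta_{i+1}|\,|\bar t_i|$. Therefore $|\bar t_{i+1}|\le(1+2s|\beta_{i+1}\bar\beta_{i+1}|)\,|\bar t_i|$. Multiplying these inequalities gives the claim.
\end{proof}

\subsection{The Three Squares Theorem and a Diagonal Normal Form}
By the three squares theorem, an integer is nonnegative if and only if it has the form $r_1^2+r_2^2+r_3^2+r_3$ with $r_i\in\Z$; see~\cite{Nathanson} and~\cite[Section~1]{Sun21}.

\begin{lemma}[Normal form]\label{lem:normal}
There is a system of $K$ equations in $w_0,\dots,w_k$, numbered $i=0,\dots,K-1$, with the following properties.
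\begin{enumerate}
\item Equation $0$ is $w_1-(1+8Ka)w_0=0$. Every other equation has the form $\sum_j\sigma_{ij}w_j^2=0$ or $\sum_j\tau_{ij}w_j=0$, with integer coefficients independent of $a$.
\item For $a\in\N$, we have $a\in\A$ if and only if the system has an integer solution with $w_0=1$ and all $w_j\equiv1\pmod{8K}$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $\omega$ monomials in $a,z_1,\dots,z_\nu$ of degree at most $\lceil\delta/2\rceil$. Introduce an integer unknown $t_\mu$ for each nonconstant such monomial $\mu$, and impose $t_a=a$. For each of the $\omega-\nu-2$ monomials $\mu$ of degree at least two, choose a proper factorization $\mu=\mu'\mu''$. Add an unknown $t'_\mu$ and the equations
\[
t'_\mu=t_{\mu'}+t_{\mu''},\qquad 2t_\mu=(t'_\mu)^2-t_{\mu'}^2-t_{\mu''}^2 .
\]
Now $P$ is a quadratic form in $1$ and the $t_\mu$. After diagonalizing, a nonzero multiple of $P$ is an integer combination of the squares of $\omega$ affine forms with integer coefficients. Add an unknown and a defining equation for each of these forms, and one equation expressing $P=0$. Finally, express $t_{z_i}\ge0$ by three more unknowns and one equation, for each $i$.

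Apart from $t_a=a$, we have $3\omega-\nu-3$ equations in $3\omega+2\nu-3$ unknowns. Each equation is linear in the unknowns and their squares. Pad the unknowns to a list $t_1=t_a,t_2,\dots,t_s$ with $s=3\omega+2\nu=k/2$. Put $w_0=1$, $w_i=1+8Kt_i$ and $w_{s+i}=1-8Kt_i$. The relation between the last two is the linear equation $w_i+w_{s+i}=2w_0$. The identities
\[
1=w_0^2,\qquad 32Kt_i=w_i^2-w_{s+i}^2,\qquad 128K^2t_i^2=w_i^2+w_{s+i}^2-2w_0^2
\]
turn each of the $3\omega-\nu-3$ equations into a diagonal quadratic one, and $t_a=a$ becomes equation $0$. This gives at most $2s<K$ equations, which we pad with trivial ones.
\end{proof}

We use the notation $\tau_{0j}$ for the coefficients of equation $0$ as well. We put $\sigma_{ij}=0$ when equation $i$ is linear and $\tau_{ij}=0$ when it is quadratic.

\subsection{Relation Combining}
In our application, one square root occurs inside the other conditions. We therefore need the following variant of the lemma of Matiyasevich and Robinson~\cite{MR}.

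\begin{lemma}\label{lem:combine}
Let $\mathbf t$ be a tuple of integer variables and put $\Omega=1+\sum t_i^2$. Let $R,D_1\in\Z[\mathbf t]$, where $D_1$ is quadratic and nonnegative at integer points, and let $D_2,S,T\in\Z[\mathbf t,\rho]$. Let $r$ be even, with $\deg S\le s$, $\deg T\le s+r$ and $\deg D_2\le2r$. Suppose that $S\ne0$ and $|T/S|\ll\Omega^{r/2}$ for all integer $\mathbf t$ and all real $\rho$ with $\rho^2=D_1$. Consider the condition
\begin{equation}\label{eq:star}
\exists\rho\in\Z\colon\quad\rho^2=D_1,\quad D_2\in\square,\quad S\mid T .
\end{equation}
Then there are $Q,\tilde Q\in\Z[\mathbf t,z]$ such that, for all integer $\mathbf t$:
\begin{enumerate}
\item $Q=0$ has a solution $z\in\N$ if and only if \eqref{eq:star} holds and $R>0$;
\item $\tilde Q=0$ has a solution $z\in\Z$ if and only if \eqref{eq:star} holds.
\end{enumerate}
Moreover, $\deg Q\le4(s+r+\deg R+2)$ and $\deg\tilde Q\le4(s+r+1)$.
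\end{lemma}
\begin{proof}
Choose integers $c,c'$ such that $W=c\,\Omega^{r/2}$ always exceeds $|T/S|+|D_2|^{1/2}$ and such that $c'\Omega\ge1+|\rho|$. Put $W'=c'\Omega W$ and $U=2R-1$, and define
\[
Q=\prod_{\pm\rho}\Big(\big(Sz-T-US(W'+W\rho)\big)^2-U^2S^2D_2\Big).
\]
The product is even in $\rho$. Replacing $\rho^2$ by $D_1$ gives an element of $\Z[\mathbf t,z]$ of the stated degree. It vanishes exactly when
\begin{equation}\label{eq:root}
z=T/S+U(W'+W\rho+J)
\end{equation}
for some $\rho$ and $J$ with $\rho^2=D_1$ and $J^2=D_2$.

Suppose that \eqref{eq:root} holds with $z\in\Z$. If $\rho$ is irrational, apply an automorphism of $\overline\Q$ that sends $\rho$ to $-\rho$, and subtract the two equations. As $|U|\ge1$, this gives $2W|U\rho|<2W|U|$, which contradicts $|\rho|\ge1$. So $\rho\in\Z$. Then $J$ is rational, hence an integer, and so $T/S\in\Z$. Conversely, \eqref{eq:star} makes the right side of \eqref{eq:root} an integer. In that case $W'+W\rho+J>|T/S|$, so $z\ge0$ if and only if $R>0$.

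For $\tilde Q$, use the same formula with $U=1$ and $W'=0$.
\end{proof}

\section{Structure of the Proof}
The unknowns $v$, $g$ and $h$ have the following roles.

The unknown $v$ determines an index $n$ through~\eqref{eq:param}. It makes available Lucas numbers $M_j$ modulo which $\alpha$ has very small order. The unknown $h$ is a Pell solution with index $m$. The residues of $m$ modulo those orders are $k+2$ independent integers $x_j$, and none of them costs an unknown.

The unknown $g$ lets the $x_j$ interact. We prescribe its residue modulo $M_j$ in terms of $x_j$, and we bound its size. The Coding Theorem (Section~\ref{sec:coding}) shows that this determines $g$ exactly. Consequently we also know $g$ modulo five further numbers $Z_1,\dots,Z_5$, where the contributions of the different $x_j$ are added together.

The Bridge Theorem (Section~\ref{sec:bridge}) imposes tests on these five residues. With $e=|x_0|$, the tests have the following effects.

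\begin{center}
\begin{tabular}{ll}
\toprule
modulus & effect\\
\midrule
$Z_3$, $Z_4$ & $|n+K|=Ke^2$\\
$Z_5$ & $\chi_e$ is large compared with $a$\\
$Z_2$ & $x_j=\pm ew_j$ with $w_j\equiv1\pmod{8K}$\\
$Z_1$ & the $w_j$ solve the system of Lemma~\ref{lem:normal}\\
\bottomrule
\end{tabular}
\end{center}

In Section~\ref{sec:final}, relation combining merges all conditions at the price of one unknown $z\in\N$. Over $\Z$, the bound on $g$ costs one further unknown $x$.

\section{Coding}\label{sec:coding}
\begin{definition}[Moduli]
Choose distinct primes $c_0,\dots,c_{k+1}>38K$. Put
\[
q_0=n+K,\qquad q_1=n+4,\qquad q_2=n+16,\qquad q_3=n+64,
\]
and define the following elements of $\LL$:
\begin{gather*}
M_j=\psi_{19n+c_j},\qquad M=\prod_{j=0}^{k+1}M_j,\qquad\Pi_j=M/M_j,\qquad N_1=\chi_{q_0},\qquad N_2=\chi_{2q_0},\\
Z_1=N_1^4,\qquad Z_2=N_2^2,\qquad Z_3=\chi_{q_1}\chi_{q_2},\qquad Z_4=\chi_{2q_1}\chi_{2q_2},\qquad Z_5=\chi_{q_3},\qquad Z=\prod_{i=1}^5Z_i .
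\end{gather*}
\end{definition}

Thus $\deg M=D$ and $\deg Z=15$. We claim that any two of
\[
M,\quad\chi_{q_0},\quad\chi_{2q_0},\quad\chi_{q_1},\quad\chi_{2q_1},\quad\chi_{q_2},\quad\chi_{2q_2},\quad\chi_{q_3}
\]
generate the unit ideal of $\LL$. The zeros of $\chi_{d(n+c)}$ are given by $(\alpha^cu)^{2d}=-1$, and those of $M_j$ have $|u|=\alpha^{-c_j/19}$. So there are no common zeros. At $n=0$ the last seven values are odd, and their indices $K,2K,4,8,16,32,64$ have distinct $2$-adic valuations. They are therefore pairwise coprime by Lemma~\ref{lem:period}(3). By parts 1 and 3 of that lemma they are also coprime to each $\psi_{c_j}$, since $c_j$ is odd. The claim now follows from Lemma~\ref{lem:crt}.

\begin{definition}[Target residues]
Put $\Lambda_j(y)=\sum_{i<K}\sigma_{ij}y^i$ and $\Theta_j(y)=\sum_{i<K}\tau_{ij}y^i$. In variables $y_0,\dots,y_{k+1}$, define
\begin{align*}
G_1&=\chi_K(y_0)^4+\sum_{j=0}^k\Big(N_1\,\chi_K(y_j)^2\Lambda_j(y_j)+N_1^2\,\chi_K(y_j)\Theta_j(y_j)\Big),\\
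G_2&=\chi_{2K}(y_0)^2+N_2\sum_{j=1}^k(y_j-y_0),\\
G_3&=y_0,\qquad G_4=\chi_K(y_0),\qquad G_5=y_0+y_{k+1}.
\end{align*}
\end{definition}

Each $G_i$ is a sum $\sum_jG_{ij}(y_j)$ of polynomials in one variable. We have $\deg G_{ij}\le\mu_j$, where $\mu_j=4K$ for $j\le k$ and $\mu_{k+1}=1$. The parameter $a$ occurs only in the term $-8KaN_1^2\chi_K(y_0)$ of $G_1$.

By Lemma~\ref{lem:crt} there are $\Phi_j\in\LL[a,y]$ such that
\begin{equation}\label{eq:Phi}
\Phi_j(y)\,\Pi_j\equiv G_{ij}(y)\pmod{Z_i}\qquad(1\le i\le5).
\end{equation}
We can take $\Phi_j$ to be a combination of $1,\chi_1(y),\dots,\chi_{\mu_j}(y)$, and for $j=0$ also of $a\chi_K(y)$, with coefficients in $\LL$ of degree at most $15$.

Now $Z$ is a product of seven factors $\kappa u+\bar\kappa u^{-1}$ and four factors $\kappa u^2+\bar\kappa u^{-2}$, each with totally positive $\kappa$. Hence $(1+\chi_n)Z$ has degree $16$, and all $33$ of its coefficients are totally positive. We add a large integer multiple of $(1+\chi_n)Z$ to every coefficient of every $\Phi_j$. This preserves~\eqref{eq:Phi}, and it gives, for all $n,x\in\Z$,
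\begin{equation}\label{eq:expand}
\Phi_j(n,\chi_x)=\sum_{\mu=0}^{\mu_j}\ \sum_{|i|\le16}\Tr\big(\kappa_{j\mu i}\,\alpha^{in+\mu x}\big).
\end{equation}
Here every $\kappa_{j\mu i}$ is totally positive. These numbers are constants, except for the $33$ numbers $\kappa_{0Ki}$. Each of those has the form $\kappa+a\kappa'$ with totally positive constants $\kappa$ and $\kappa'$.

\begin{definition}[Code]
The \emph{code} of $\mathbf x=(x_0,\dots,x_{k+1})\in\Z^{k+2}$ at an admissible $n$ is the integer
\[
\code(n,\mathbf x)=\sum_{j=0}^{k+1}\Phi_j(n,\chi_{x_j})\,\Pi_j(n).
\]
\end{definition}

By~\eqref{eq:Phi} and~\eqref{eq:expand}, the code is positive when $n>0$, and it satisfies
\begin{gather}
\code(n,\mathbf x)\equiv G_i(\chi_{x_0},\dots,\chi_{x_{k+1}})\pmod{Z_i}\qquad(1\le i\le5),\label{eq:residues}\\
|\code(n,\mathbf x)|\ll(a+1)\,\alpha^{(D-3)|n|+\max_j\mu_j|x_j|}.\label{eq:size}
\end{gather}

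\paragraph{The Coding Theorem.}
For a large positive integer $C$, put
\[
R=v^{2D-2}-C(a^2+1)^{34}\big(g^2+v^{2D-4}\big),
\]
and define the real number $\lambda$ by $\alpha^{2\lambda}=C(a^2+1)^{34}$.

\begin{theorem}[Coding Theorem]\label{thm:coding}
The following holds if $C$ is large enough. Let $a\in\N$, let $n$ be admissible, and let $g,m\in\Z$ satisfy
\[
R>0\qquad\text{and}\qquad g\equiv\code\big(n,(m,\dots,m)\big)\pmod M .
\]
Then $|n|>\lambda$, and $g=\code(n,\mathbf x)$ for some $\mathbf x$ with $\mu_j|x_j|\le2|n|-\lambda+O(1)$ for all $j$.
\end{theorem}
\begin{proof}
From $R>0$ we get $\alpha^\lambda<v<\alpha^{|n|}$ and $|g|<\alpha^{-\lambda}v^{D-1}$. So $|n|>\lambda$ is large, and
\begin{equation}\label{eq:small}
|g/M|\ll\alpha^{-|n|-\lambda}.
\end{equation}
Put $n_j=|19n+c_j|=19|n|+O(1)$. Then $M_j=\epsilon\psi_{n_j}$, where $\epsilon$ is the sign of $n$.

\emph{Reducing the exponents.} Choose $r_{j\mu i}\in[-n_j,n_j]$ congruent to $in+\mu m$ modulo $2n_j$, and put
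\[
H_j=\sum_{\mu,i}\Tr\big(\kappa_{j\mu i}\,\alpha^{r_{j\mu i}}\big).
\]
Fix a positive integer $L_0$, independent of $a$, such that all $L_0\kappa_{j\mu i}$ lie in $\OO$. Lemma~\ref{lem:period}(1) gives $L_0H_j\equiv L_0\Phi_j(n,\chi_m)\pmod{M_j}$. Hence
\[
t=L_0\sum_j\frac{H_j}{\psi_{n_j}}-\epsilon L_0\frac gM
\]
is an integer, and $|t|\ll a+1$.

\emph{The integer $t$ is zero.} Each term of the sum can be written as
\[
\frac{L_0\Tr(\kappa\alpha^r)}{\psi_{n_j}}=\beta+O\big((a+1)\alpha^{-19|n|}\big),\qquad\beta=\sqrt\Delta\,L_0\kappa^*\alpha^{|r|-n_j}\in\OO,
\]
where $\kappa^*$ is $\kappa$ or $\bar\kappa$. Together with~\eqref{eq:small}, this gives
\[
\Big|t-\sum\beta\Big|\ll\alpha^{-2\lambda}\ll C^{-1}(a+1)^{-68}.
\]
Every $\beta$ has $\beta>0>\bar\beta$, so no nonempty subsum of the $\beta$ is rational. The number of terms is constant. The norms $|\beta\bar\beta|$ are $O(1)$, except for $33$ of them, which are $O((a+1)^2)$. If $t\ne0$, Lemma~\ref{lem:gap} therefore gives $|t-\sum\beta|\gg(a+1)^{-67}$. This is impossible for large $C$. Hence $t=0$, that is, $g=\sum_jH_j\Pi_j$.

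\emph{Identifying the exponents.} All terms of $\sum_jH_j/\psi_{n_j}=|g/M|$ are positive, so each is at most $|g/M|$. By~\eqref{eq:small},
\[
|r_{j\mu i}|\le18|n|-\lambda+O(1)\le18|n| .
\]
The integer $r_{j,\mu,i+1}-r_{j\mu i}-n$ is a multiple of $2n_j$ of absolute value at most $37|n|<2n_j$, so it vanishes. Thus $r_{j\mu i}=r_{j\mu0}+in$. Taking $i=\pm16$ gives
\[
|r_{j\mu0}|\le2|n|-\lambda+O(1)\le2|n| .
\]
Put $x_j=r_{j10}$. In the same way, $r_{j,\mu+1,0}-r_{j\mu0}-x_j$ is a multiple of $2n_j$ of absolute value at most $6|n|$, so it vanishes. Hence $r_{j\mu i}=in+\mu x_j$ for all $\mu$ and $i$. This gives the bound on $x_j$, and $H_j=\Phi_j(n,\chi_{x_j})$ by~\eqref{eq:expand}.
\end{proof}

\section{The Pell Equation and the Bridge Theorem}\label{sec:bridge}
By Lemma~\ref{lem:crt} there are $E,E'\in\LL$ of degree at most $15$ such that
\[
EM\equiv1\ (\mathrm{mod}\ Z_4),\quad E\equiv0\ (\mathrm{mod}\ Z/Z_4),\qquad
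E'M\equiv1\ (\mathrm{mod}\ Z_1Z_2),\quad E'\equiv0\ (\mathrm{mod}\ Z_3Z_4Z_5).
\]
These are the last Lucas polynomials we need, so $L$ can be fixed at this point, and $C$ after it.

\begin{definition}[Tests]
Put
\[
\Gamma=A_0+M\big(E\,(g-A_0)+E'\,(2-A_0)\big),\qquad y=(A-2)h^2+2 .
\]
The \emph{tests} are the five divisibilities
\begin{subequations}\label{eq:tests}
\begin{align}
M&\ \Big|\ g-\sum_j\Phi_j(n,y)\,\Pi_j,\label{eq:tM}\\
Z_1Z_2&\ \big|\ g(gh-1),\label{eq:t12}\\
Z_3&\ \big|\ g-y,\label{eq:t3}\\
Z_4&\ \big|\ (g^2-4)h^2+2-\chi_{2q_0},\label{eq:t4}\\
Z_5&\ \big|\ g.\label{eq:t5}
\end{align}
\end{subequations}
\end{definition}

The number $\Gamma$ is congruent to $A_0$ modulo $MZ_3$, to $g$ modulo $Z_4$, and to $2$ modulo $Z_1Z_2$. Suppose that $h=\psi_m(\Gamma^*)$, where $\Gamma^*\equiv\Gamma\pmod{MZ}$. Since $\chi_2(A_0)=A$, the identities~\eqref{eq:ident} give
\begin{equation}\label{eq:read}
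\begin{aligned}
y&\equiv\chi_m&&\pmod{MZ_3},\\
(g^2-4)h^2+2&\equiv\chi_{2m}(g)&&\pmod{Z_4},\\
h&\equiv m&&\pmod{Z_1Z_2}.
\end{aligned}
\end{equation}

\begin{theorem}[Bridge Theorem]\label{thm:bridge}
The following holds for all $a\in\N$ if $C$ is large enough.
\begin{enumerate}
\item Let $n$ be admissible and let $g,m,\Gamma^*\in\Z$, with $R>0$ and $\Gamma^*\equiv\Gamma\pmod{MZ}$. If $h=\psi_m(\Gamma^*)$ satisfies the tests, then $a\in\A$.
\item Let $a\in\A$. Then there are an admissible $n>0$, an integer $g>0$ with $R>0$, and a residue class consisting of odd integers, with the following property. For every $m$ in this class and every $\Gamma^*\equiv\Gamma\pmod{MZ}$, the number $h=\psi_m(\Gamma^*)$ satisfies the tests.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of part 1]
By~\eqref{eq:tM} and~\eqref{eq:read}, the Coding Theorem applies. So $g=\code(n,\mathbf x)$, and $g$ has the residues~\eqref{eq:residues}. Put $y_j=\chi_{x_j}$ and $e=|x_0|$. For large $C$ we have $|x_j|\le|n|/(2K)$ for all $j\le k$.

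\medskip\noindent\emph{Step 1: $|q_0|=Ke^2$.}
Let $i\in\{1,2\}$. Test~\eqref{eq:t3} gives $\chi_m\equiv\chi_{x_0}\pmod{\chi_{q_i}}$, so $m\equiv\pm x_0\pmod{4q_i}$ by Lemma~\ref{lem:period}(2). Since $g\equiv\chi_{Kx_0}\pmod{Z_4}$, test~\eqref{eq:t4} gives $\chi_{2Kmx_0}\equiv\chi_{2q_0}\pmod{\chi_{2q_i}}$. So $Kmx_0\equiv\pm q_0\pmod{4q_i}$, and therefore
\[
Ke^2\equiv\pm q_0\pmod{4q_i}.
\]
The number $q_0$ is odd because $n$ is even. Reducing modulo $4$ shows that the sign is the same for $i=1$ and $i=2$. As $\gcd(q_1,q_2)$ divides $12$, the least common multiple of $4q_1$ and $4q_2$ is at least $|q_1q_2|/3$. For large $|n|$ this exceeds $n^2/(4K)+|q_0|\ge Ke^2+|q_0|$. Hence $Ke^2=|q_0|$. In particular, $e$ is odd.

\medskip\noindent\emph{Step 2: $e$ is large.}
Test~\eqref{eq:t5} gives $\chi_{x_{k+1}}\equiv-\chi_{x_0}\pmod{\chi_{q_3}}$, so $x_{k+1}\equiv2q_3\pm x_0\pmod{4q_3}$. Hence $|x_{k+1}|+e\ge2|q_3|\ge2|n|-128$. The Coding Theorem gives $|x_{k+1}|\le2|n|-\lambda+O(1)$, and so
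\begin{equation}\label{eq:elarge}
e\ge\lambda-O(1),\qquad\chi_e\gg\sqrt C\,(a+1)^2 .
\end{equation}

\medskip\noindent\emph{Step 3: two hidden moduli.}
Put $\eps_1=\chi_{Ke}$ and $\eps_2=\chi_{2Ke}$, and let $\ell=\pm e$ be congruent to $1$ modulo $4$. By Step 1 we have $N_i=\chi_e(\eps_i)$, so~\eqref{eq:linear} gives
\begin{equation}\label{eq:Ni}
N_i\equiv\ell\eps_i\pmod{\eps_i^3}\qquad(i=1,2).
\end{equation}
Now $g\equiv\eps_1^4\pmod{N_1}$ and $g\equiv\eps_2^2\pmod{N_2}$. Thus $\eps_i\mid g$, and $gh-1$ is coprime to $\eps_i$. Test~\eqref{eq:t12} therefore yields
\begin{equation}\label{eq:hidden}
\eps_1^4\mid g\qquad\text{and}\qquad\eps_2^2\mid g .
\end{equation}

\medskip\noindent\emph{Step 4: $x_j\equiv\pm e\pmod{8Ke}$ for $1\le j\le k$.}
Put $f=2Ke$ and $\Sigma=\sum_{j=1}^k(y_j-y_0)$. From the form of $G_2$, together with~\eqref{eq:Ni} and~\eqref{eq:hidden}, we get $\chi_f\mid e\Sigma$. Reducing each $y_j$ by Lemma~\ref{lem:period}(2) gives
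\[
\Sigma\equiv\sum_{0\le r<f}\gamma_r\chi_r\pmod{\chi_f},\qquad\gamma_r\in\Z,\quad\sum_r|\gamma_r|\le2k .
\]
Write $e\sum_r\gamma_r\chi_r=t\chi_f$ with $t\in\Z$. Since $\chi_f>2k\chi_{f-1}$, we have $|t|<e$. Moreover,
\[
\Big|t-\sum_re\gamma_r\alpha^{r-f}\Big|=\alpha^{-f}\Big|\sum_re\gamma_r\alpha^{-r}-t\alpha^{-f}\Big|\ll e\,\alpha^{-f}.
\]
Suppose that $t\ne0$. Then $t\notin e\OO$, so no subsum of the terms $e\gamma_r\alpha^{r-f}$ equals $t$. By Lemma~\ref{lem:gap}, the left side is $\gg e^{-4k-1}$. This is impossible for large $e$.

So $t=0$. The inequalities $\chi_{r+1}>2k\chi_r$ then force all $\gamma_r$ to vanish. The terms $-y_0$ contribute $-k$ to $\gamma_e$, and each $y_j$ contributes at most $1$. Hence $y_j\equiv\chi_e\pmod{\chi_f}$ for all $1\le j\le k$, and the claim follows from Lemma~\ref{lem:period}(2).

\medskip\noindent\emph{Step 5: the equations.}
For $0\le j\le k$ we can now write $x_j=\pm ew_j$, with $w_j\equiv1\pmod{8K}$ and $w_0=1$. Put $b=\chi_e$. Lemma~\ref{lem:period}(2) and~\eqref{eq:linear} give
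\[
y_j\equiv b\pmod{\eps_1},\qquad\chi_K(y_j)=\chi_{w_j}(\eps_1)\equiv w_j\eps_1\pmod{\eps_1^3}.
\]
Substituting these congruences and~\eqref{eq:Ni} into $G_1$, we obtain
\begin{equation}\label{eq:key}
g\equiv\ell\eps_1^3\sum_{i<K}F_i\,b^i\pmod{\eps_1^4},\qquad\text{where}\quad F_i=\sum_{j=0}^k\big(\sigma_{ij}w_j^2+\ell\,\tau_{ij}w_j\big).
\end{equation}
By~\eqref{eq:hidden}, $\eps_1$ divides $\sum_i\ell F_ib^i$. Since $|w_j|\le|n|/e\ll e$, we have $|\ell F_i|\ll(a+1)e^3$. By~\eqref{eq:elarge} and $b>\alpha^e$, it follows that $|\ell F_i|<b/4$ for large $C$. Then
\[
\Big|\sum_{i<K}\ell F_ib^i\Big|<\frac{b^K}2<\alpha^{Ke}<\eps_1 .
\]
So the sum is zero, and hence each $F_i$ is zero. Up to a nonzero factor, $F_i$ is the left side of equation $i$ in Lemma~\ref{lem:normal}. Therefore $a\in\A$.
\end{proof}

\begin{proof}[Proof of part 2]
Take a solution $w_0=1,w_1,\dots,w_k$ as in Lemma~\ref{lem:normal}. Let $e$ be a prime, large in terms of $a$, $C$ and the $w_j$, and put $n=K(e^2-1)$. Then $q_0=Ke^2$. By Dirichlet's theorem we may take $e\equiv1$ modulo any fixed integer, so we may assume that $n$ is a multiple of any fixed integer. In particular we take $n$ admissible.

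Put $n_j=19n+c_j$, which is odd. The greatest common divisor of two of the $n_j$, or of some $n_j$ and $q_1$ or $q_2$, divides a nonzero constant. We take $n$ to be a multiple of all these constants. Each such divisor then divides both constant terms, and so equals $1$.

\medskip\noindent\emph{Choice of $g$.}
Put
\[
x_j=ew_j\quad(0\le j\le k),\qquad x_{k+1}=2q_3-e,\qquad g=\code(n,\mathbf x)>0 .
\]
All $x_j$ are odd, and $\mu_j|x_j|\le2n+128-e$ for large $e$. By~\eqref{eq:size} we have $g\ll(a+1)\alpha^{(D-1)n-e}$, while $v\asymp\alpha^n$. So $R>0$ for large $e$. Test~\eqref{eq:t5} holds by~\eqref{eq:residues} and Lemma~\ref{lem:period}(2).

Define $\eps_1$, $\eps_2$ and $\ell$ as in Step 3. The congruences~\eqref{eq:Ni} and~\eqref{eq:key} hold by the same computations. All $F_i$ vanish, so $\eps_1^4\mid g$. Also $\chi_{x_j}\equiv\chi_e\pmod{\eps_2}$ for $j\le k$, so the form of $G_2$ gives $\eps_2^2\mid g$.

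Write $N_i=\eps_iN_i'$ and $N'=(N_1')^4(N_2')^2$. By~\eqref{eq:Ni} we have $N_i'\equiv\ell\pmod{\eps_i}$. As $e$ is prime, $\eps_i=\chi_e(\chi_{iK})\equiv\chi_{iK}\pmod e$, which is nonzero for large $e$. Hence $N_i'$ is coprime to $\eps_i$. Since $g$ is congruent to a power of $\eps_i$ modulo $N_i$, it follows that $g$ is coprime to $N'$.

\medskip\noindent\emph{The number $N'$ is coprime to $2q_1q_2\prod_jn_j$.}
Let $\pi$ be a prime factor of $N_i'$. It is odd because $3\nmid q_0$. By Lemma~\ref{lem:period}(3), the order of $\alpha$ modulo a prime above $\pi$ divides $4iKe^2$ but not $2iKe^2$. If $e^2$ did not divide this order, we would get $\alpha^{2iKe}\equiv-1$ and so $\pi\mid\eps_i$, which is false. Hence $\pi\equiv\pm1\pmod{e^2}$.

Each of $q_1$, $q_2$ and $n_j$ has the form $ce^2+c'$, where $(c,c')$ is $(K,4-K)$, $(K,16-K)$ or $(19K,c_j-19K)$. In every case $c'\ne0$ and $c'\nmid c$. Suppose that $ce^2+c'=\pi c''$. For large $e$ we have $0<c''\le c+1$ and $c''\equiv\pm c'\pmod{e^2}$, so $c''=|c'|$. Then $c'\mid ce^2$, and so $c'\mid c$ because $e$ is a large prime. This is a contradiction.

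\medskip\noindent\emph{Choice of $m$.}
By the Chinese remainder theorem, the congruences
\[
m\equiv x_j\pmod{n_j}\quad(0\le j\le k+1),\qquad m\equiv e\pmod{8q_1q_2},\qquad gm\equiv1\pmod{N'}
\]
define a residue class of odd integers. Let $m$ lie in this class, and let $h=\psi_m(\Gamma^*)$, so that~\eqref{eq:read} holds.

Since $m\equiv x_j\pmod{2n_j}$, we have $y\equiv\chi_{x_j}\pmod{M_j}$, and~\eqref{eq:tM} follows. Since $m\equiv e\pmod{8q_1q_2}$, we have
\[
y\equiv\chi_e\equiv g\pmod{Z_3},\qquad\chi_{2m}(g)\equiv\chi_{2Kme}\equiv\chi_{2Ke^2}=\chi_{2q_0}\pmod{Z_4}.
\]
These are~\eqref{eq:t3} and~\eqref{eq:t4}. Finally, the coprime numbers $\eps_1^4$ and $\eps_2^2$ divide $g$, and $N'$ divides $gh-1$. The product of the three is $Z_1Z_2$, which proves~\eqref{eq:t12}.
\end{proof}

\section{Four Unknowns in $\N$ and Five in $\Z$}\label{sec:final}

\paragraph{Merging the Tests.}
From now on we regard all our expressions as elements of $\Z[a,v,g,h,\rho]$ via~\eqref{eq:param}. Put $D_1=v(1+\Delta L^2v)$, which is nonnegative for all $v\in\Z$, and put $S=MZ$. Divide the right side of each test by its modulus, and write the sum of the five fractions as $T/S$. At admissible $n$ the five moduli are pairwise coprime, so the tests hold if and only if $S\mid T$. Counting degrees gives
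\begin{equation}\label{eq:degrees}
\deg S\le D+15,\quad\deg T\le D+8K+15\le2D+15,\quad\deg\Gamma\le D+16,\quad\deg R\le2D+64 .
\end{equation}

We also need estimates when $\rho$ is irrational. Let $v\in\Z$ and $\rho^2=D_1$. If $v=0$, the five moduli are integers greater than $1$. If $v\ne0$, then $u=(X+Y\sqrt\Delta)/2$ is real and $|u+u^{-1}|=|X|\ge L^2|v|$. As $L$ is large, each modulus $f$ then satisfies $|f|\ge2$ and $|f|\asymp|v|^{\deg f}$. In each of the five fractions, the degree of the numerator in $(v,\rho)$ is at most that of the denominator, and its degree in $(a,g,h)$ is at most $8K\le D$. Hence
\begin{equation}\label{eq:quotient}
|S|\ge2,\qquad|T/S|\ll(1+a^2+g^2+h^2)^{D/2}.
\end{equation}
Finally, $S>0$ at every admissible $n$. Indeed, $Z>0$. Either $n=0$ or $|n|$ is large, so the $k+2$ factors of $M$ have a common sign, and $k+2$ is even.

\paragraph{Removing the Inequality.}
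The next lemma expresses a sign condition by one unknown and one congruence. The witness for that congruence will be supplied by $h$.

\begin{lemma}\label{lem:sign}
For integers $S>0$, $R$ and $x$, put
\[
R_2=4R-3,\qquad R_1=1+4SR_2,\qquad p=1+2SR_2(4+R_1x).
\]
If $R_1R_2$ is a square modulo $p$, then $R>0$. Conversely, if $R>0$, then there are values of $x$ for which $p$ is an arbitrarily large prime and $R_1R_2$ is a square modulo $p$.
\end{lemma}
\begin{proof}
The numbers $R_1$ and $R_2$ are congruent to $1$ modulo $4$. Both are positive if $R>0$, and both are negative otherwise. We have $p\equiv1\pmod{2SR_2}$ and $p\equiv-1\pmod{R_1}$. Since $R_1R_2$ is positive and congruent to $1$ modulo $4$, reciprocity for the Jacobi symbol gives
\[
\Big(\frac{R_1R_2}{|p|}\Big)=\Big(\frac{p}{R_1R_2}\Big)=\Big(\frac{-1}{|R_1|}\Big).
\]
This equals $1$ if and only if $R>0$, which proves the first claim. As $x$ varies, $p$ runs through a residue class coprime to its modulus $2SR_1R_2$. The second claim follows from Dirichlet's theorem.
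\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unknowns}]
\emph{Four unknowns.} Apply Lemma~\ref{lem:combine}(1) with $\mathbf t=(a,v,g,h)$ and
\[
D_2=(\Gamma^2-4)h^2+4,\qquad s=D+15,\qquad r=D+18 .
\]
Its hypotheses hold by~\eqref{eq:degrees} and~\eqref{eq:quotient}. We obtain $Q$ with
\[
\deg Q\le4(4D+99)=304k+1004=\eta_\N(\nu,\delta).
\]
Statement 2 trivially implies statement 3. Assume statement 3. By Lemmas~\ref{lem:combine} and~\ref{lem:admissible}, $v$ comes from an admissible $n$ for which $R>0$, $D_2\in\square$ and $S\mid T$. By Lemma~\ref{lem:pell}, $h=\psi_m(\Gamma)$ for some $m$. Part 1 of the Bridge Theorem gives statement 1.

Now assume statement 1. Take $n$, $g$ and a positive $m$ from part 2 of the Bridge Theorem, and put $h=\psi_m(\Gamma)$. Then $v>0$ and $g>0$. We have $|\Gamma|\ge2$, since $\Gamma\equiv2\pmod{Z_1Z_2}$. As $m$ is odd, $h=\psi_m(|\Gamma|)>0$. Lemma~\ref{lem:combine} supplies $z\in\N$, so statement 2 holds.

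\medskip\noindent\emph{Five unknowns.} Define $R_1$, $R_2$ and $p$ as in Lemma~\ref{lem:sign}, with a new unknown $x$. Put
\[
\Gamma^*=2+p(\Gamma-2),\qquad D_2^*=\big((\Gamma^*)^2-4\big)h^2+4,\qquad S^*=Sp,\qquad T^*=pT+S(h^2-R_1R_2).
\]
At admissible $n$ we have $p\equiv1\pmod S$. So $\Gamma^*\equiv\Gamma\pmod S$, and $S^*\mid T^*$ if and only if both $S\mid T$ and $p\mid h^2-R_1R_2$. From~\eqref{eq:degrees} we get
\begin{gather*}
\deg R_1\le3D+79,\qquad\deg p\le6D+159,\qquad\deg\Gamma^*\le7D+175,\\
\deg S^*\le7D+174,\qquad\deg T^*\le8D+174 .
\end{gather*}
For real $\rho$ with $\rho^2=D_1$, the bound $|S|\ge2$ gives $|R_1|\ge7$. Hence $|4+R_1x|\ge3$ and $|p|\ge1$. Therefore $|T^*/S^*|\le|T/S|+h^2+|R_1R_2|$, where $\deg R_1R_2\le5D+143$. So Lemma~\ref{lem:combine}(2) applies to $D_2^*$, $S^*$ and $T^*$, with $\mathbf t=(a,v,g,h,x)$, $s=7D+174$ and $r=7D+176$. We obtain $\tilde Q$ with
\[
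\deg\tilde Q\le4(14D+351)=1064k+3532=\eta_\Z(\nu,\delta).
\]

Assume statement 4. As before, $v$ comes from an admissible $n$, the tests hold, and $h=\psi_m(\Gamma^*)$ for some $m$. In addition $p\mid h^2-R_1R_2$, so $R>0$ by Lemma~\ref{lem:sign}. Part 1 of the Bridge Theorem gives statement 1.

Conversely, assume statement 1. Take $n$, $g$ and the residue class from part 2 of the Bridge Theorem. By Lemma~\ref{lem:sign}, we can choose $x$ so that $p$ is a prime exceeding the modulus of that class and $R_1R_2$ is a square modulo $p$. Choose $m$ in the class with $m^2\equiv R_1R_2\pmod p$, and put $h=\psi_m(\Gamma^*)$. Then $D_2^*\in\square$ and the tests hold. Since $\Gamma^*\equiv2\pmod p$, we have $h\equiv m\pmod p$, and so $S^*\mid T^*$. Lemma~\ref{lem:combine} gives statement 4.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs} and Corollary~\ref{cor:htp}]
Represent a given recursively enumerable set over $\N$ with $\nu$ unknowns and degree at most $\delta$, and apply Theorem~\ref{thm:unknowns}. This proves Theorem~\ref{thm:pairs}. For $(58,4)$ we have $\omega=1830$, and for $(47,4)$ we have $\omega=1225$, which gives the numerical pairs. Applying the latter pairs to an undecidable recursively enumerable set gives the corollary.
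\end{proof}

\section{Conclusion}
Every recursively enumerable set is represented by an equation in four unknowns, of which only one has to be restricted to $\N$, and by an equation in five unrestricted integer unknowns. In both cases the degree is below $10^7$. It is this small because each unknown of the diagonal normal form adds only a constant to the degree, whereas the digit coding used in~\cite{BD} multiplies the degree by a constant for each unknown of $P$. Unlike the theorem of~\cite{BD}, the present proof has not been checked by a proof assistant.

\paragraph{Outlook.}
We have not reached four unknowns over $\Z$. The only obstacle in this construction is the inequality $R>0$, which bounds the code and costs the unknown $x$. Equations in one unknown are decidable, so the cases left open are two and three unknowns over $\N$, and two, three and four over $\Z$. The degree bounds are linear in the size of the normal form, and a universal system designed for Lemma~\ref{lem:normal} should lower them further.

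\begin{thebibliography}{99}
\bibitem{BD} J.~Bayer and M.~David. A formal proof of complexity bounds on Diophantine equations. In \emph{ITP 2025}, LIPIcs 352, Article~3. arXiv:2505.16963.
\bibitem{BDHMS} J.~Bayer, M.~David, M.~Ha{\ss}ler, Yu.~Matiyasevich and D.~Schleicher. Diophantine equations over $\Z$: universal bounds and parallel formalization. arXiv:2506.20909.
\bibitem{DPR} M.~Davis, H.~Putnam and J.~Robinson. The decision problem for exponential Diophantine equations. \emph{Ann. of Math.} 74 (1961), 425--436.
\bibitem{Jones} J.~P.~Jones. Universal Diophantine equation. \emph{J. Symbolic Logic} 47 (1982), 549--571.
\bibitem{M70} Yu.~Matiyasevich. Enumerable sets are Diophantine. \emph{Soviet Math. Dokl.} 11 (1970), 354--357.
\bibitem{MR} Yu.~Matiyasevich and J.~Robinson. Reduction of an arbitrary Diophantine equation to one in 13 unknowns. \emph{Acta Arith.} 27 (1975), 521--553.
\bibitem{Nathanson} M.~B.~Nathanson. \emph{Additive Number Theory: The Classical Bases}. Springer, 1996.
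\bibitem{Putnam} H.~Putnam. An unsolvable problem in number theory. \emph{J. Symbolic Logic} 25 (1960), 220--232.
\bibitem{JR} J.~Robinson. Definability and decision problems in arithmetic. \emph{J. Symbolic Logic} 14 (1949), 98--114.
\bibitem{Sun21} Z.-W.~Sun. Further results on Hilbert's tenth problem. \emph{Sci. China Math.} 64 (2021), 281--306.
\bibitem{Sun26} Z.-W.~Sun. On Hilbert's tenth problem over the integers with few unknowns. Preprint, 2026. arXiv:2609.01594.
\bibitem{SunQ} Z.-W.~Sun. 27 unknowns for Hilbert's tenth problem over the rationals. Preprint, 2026. arXiv:2610.20691. The reciprocity argument is cited from the version with 38 unknowns in its title.
\end{thebibliography}

\end{document}
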